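\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\QS}{QS}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\id}{id}

\title{Rigidity for groups of quasisymmetric homeomorphisms\\ and quasi-isometry groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be the sphere at infinity of a real or complex hyperbolic space. We prove that the group of quasisymmetric homeomorphisms of $S$ has only one faithful quasisymmetric action on a compact, connected, doubling metric space, namely its action on $S$. No continuity is assumed, and the dimension of the space is unrestricted.

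It follows that in no dimension can the quasiconformal homeomorphisms of the sphere be extended to the ball by a group homomorphism. For the circle this was Sullivan's Dream Problem, settled by Epstein and Markovic. We also show that every embedding of the quasi-isometry group of a real or complex hyperbolic space into that of a hyperbolic group is induced by a quasi-isometry.
\end{abstract}

\section{Introduction}

\begin{definition}
Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ of one metric space in another is \emph{$\eta$-quasisymmetric} if
\[ \frac{d(fx,fy)}{d(fx,fz)}\le \eta\left(\frac{d(x,y)}{d(x,z)}\right)\qquad\text{whenever } x\ne z. \]
The self-homeomorphisms of $X$ that are $\eta$-quasisymmetric for some $\eta$ form a group $\QS(X)$.
\end{definition}

On a closed Riemannian manifold of dimension at least two, $\QS$ is the group of quasiconformal homeomorphisms. On the boundary of a hyperbolic space it is the group of boundary values of quasi-isometries. We ask which of these groups contain which others. For neighboring classes of maps there are many inclusions.
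\begin{itemize}
\item The map $f\mapsto f\times\id$ embeds the diffeomorphism, bi-Lipschitz and homeomorphism groups of $M$ in those of $M\times M'$.
\item Coning embeds the bi-Lipschitz and homeomorphism groups of $S^n$ in those of the ball.
\item The Poincar\'e extension embeds the M\"obius group of $S^n$ in that of $S^{n+1}$.
\end{itemize}
In those settings the natural general statement is that an embedding cannot lower dimension. Ghys \cite{Ghys} asked for such a theorem for diffeomorphism groups and Hurtado \cite{Hurtado} proved it. Chen and Mann \cite{CM} treated homeomorphism groups.

Products and cones destroy quasisymmetry, but one might hope for a better construction. Sullivan's \emph{Dream Problem} asked for a homomorphism extending each quasisymmetric homeomorphism of the circle to a quasiconformal homeomorphism of the disc. Epstein and Markovic \cite{EM} proved that there is none. Their theorem concerns the circle, and homomorphisms that are extensions. Isomorphisms between transformation groups can be handled by Rubin's reconstruction theorem \cite{Rubin}, but we know of no earlier solution of the extension problem for all spheres, or of the general embedding problem. We solve both.

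By a \emph{standard sphere} we mean either the round sphere $S^n$, $n\ge1$, or the sphere $S^{2n+1}$, $n\geq1$, with a Carnot--Carath\'eodory metric for its usual contact structure. These are the boundaries of the real and complex hyperbolic spaces. A metric space is \emph{doubling} if each ball is covered by a bounded number of balls of half the radius.

\begin{theorem}\label{sphere thm}
Let $S$ be a standard sphere and $X$ a compact, connected, doubling metric space. Every injective homomorphism $\phi:\QS(S)\to\QS(X)$ has the form $\phi(f)=\psi f\psi^{-1}$ for a quasisymmetric homeomorphism $\psi:S\to X$.
\end{theorem}

We deduce this from a structure theorem for arbitrary manifolds. Let $M$ be a closed connected manifold of positive dimension, with either a Riemannian metric, or a cooriented contact structure and a Carnot--Carath\'eodory metric (in which case $\dim M\ge 3$). Write $\D(M)$ for the identity component of its group of smooth diffeomorphisms, respectively contactomorphisms. Call $G\subset\QS(M)$ \emph{locally full} if it is a subgroup containing all elements supported in a coordinate chart, in the sense of Section \ref{structure sec}. Examples are $\QS(M)$ and, for orientable $M$, its orientation preserving subgroup. Such a group contains $\D(M)$.

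Recall that $X$ is \emph{uniformly perfect} if there is $c>0$ such that $B(x,r)\setminus B(x,cr)$ is nonempty whenever $B(x,r)\neq X$. Connected spaces have this property.

\begin{theorem}\label{cover thm}
Let $G\subset\QS(M)$ be locally full, let $X$ be compact, doubling and uniformly perfect, and let $\phi:G\to\QS(X)$ be a homomorphism that is nontrivial on $\D(M)$. Let $Y\subset X$ be the open set of points not fixed by $\phi(\D(M))$. Then $Y$ is $G$-invariant, and there is a $G$-equivariant covering map $\pi:Y\to M$. If $\dim M\ge2$, then $\pi$ is locally quasisymmetric.
\end{theorem}

\subsection{Main applications}

The following consequences are proved in Section \ref{applications sec}.

\medskip
\noindent\textit{I. Extension problems.} Each quasisymmetric homeomorphism of $S^n$ has a quasiconformal extension to the ball, by Beurling and Ahlfors \cite{BA} for $n=1$ and Tukia and V\"ais\"al\"a \cite{TVext} in general. These extensions cannot be chosen compatibly with composition. In fact the boundary values play no role in the obstruction.

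\begin{corollary}\label{dream cor}
For every $n\ge1$, the group of orientation preserving quasisymmetric homeomorphisms of $S^n$ is not isomorphic to any group of quasiconformal homeomorphisms of the ball $B^{n+1}$.
\end{corollary}

\noindent\textit{II. Quasi-isometry groups.} Let $\QI(Z)$ denote the group of self-quasi-isometries of $Z$, modulo those at bounded distance from the identity.

\begin{corollary}\label{qi cor}
Let $Z$ be a real or complex hyperbolic space of real dimension at least two. Let $Z'$ be a nonelementary hyperbolic group or a rank one symmetric space of noncompact type. Every injective homomorphism $\QI(Z)\to\QI(Z')$ is conjugation by a quasi-isometry $Z\to Z'$. In particular, every injective endomorphism of $\QI(Z)$ is an inner automorphism.
\end{corollary}

\noindent\textit{III. Dimension.} The quasiconformal analogue of the inequality of Ghys and Hurtado is an equality.

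\begin{corollary}\label{dim cor}
If $M$ and $M'$ are closed connected Riemannian manifolds of positive dimension and $\QS(M)$ embeds in $\QS(M')$, then $\dim M=\dim M'$, and an open subset of $M'$ covers $M$.
\end{corollary}

\section{The structure of $\QS(M)$}\label{structure sec}

We collect here the constructions of maps with controlled distortion that the proof requires. Commutators are $[a,b]=aba^{-1}b^{-1}$. If $B$ is a ball, $\lambda B$ is the concentric ball with $\lambda$ times the radius.

A smooth vector field is \emph{admissible} if we are in the Riemannian case, or if it is a contact field. For a smooth function $\chi$ and an admissible field $V$, let $\chi\cdot V$ be the usual product in the first case. In the second case let it be the contact field whose Hamiltonian is $\chi$ times that of $V$. For an open set $U$, let $\D(U)$ be the group of time-one maps of time-dependent admissible fields supported in a compact subset of $U$. These maps are bi-Lipschitz, with constant controlled by the first derivatives of the map and its inverse. A $\Lambda$-bi-Lipschitz map is $\eta$-quasisymmetric for $\eta(t)=\Lambda^2t$.

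\bigskip
\noindent\textbf{Charts.} Let $N$ be Euclidean space in the Riemannian case, and the Heisenberg group with its Carnot--Carath\'eodory metric in the contact case, with $\dim N=\dim M$. Write $0$ for its identity, $\|x\|=d(0,x)$, and $\delta_t$ for the dilation that multiplies distances by $t$. A \emph{similarity} is a dilation followed by a left translation. Conjugation by a similarity preserves the class of $\eta$-quasisymmetric maps.

A \emph{chart} is a smooth bi-Lipschitz embedding of $B(0,100)\subset N$ in $M$, required to be a contact embedding in the contact case. Each point of $M$ is the center of charts with arbitrarily small image. We identify $B(0,100)$ with its image, and say that a map is \emph{supported in the chart} if its support lies in $B(0,10)$.

Such a map, extended by the identity, is quasisymmetric on $N$ if and only if it is so on $M$. Indeed, the two metrics are comparable on the chart, and distances from points outside $B(0,20)$ change by at most a bounded factor. Given a chart, put
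\[ \Q(\eta)=\{\text{$\eta$-quasisymmetric homeomorphisms of $N$ supported in $B(0,10)$}\}\subset\QS(M). \]

We use two kinds of truncated similarities. Cutting off the isotopy $x\mapsto\delta_t(u)x$ gives a uniformly bi-Lipschitz family $\tau_u\in\D(B(0,10))$, for $\|u\|\le4$, such that $\tau_u$ is left translation by $u$ on $B(0,5)$.

Next, let $E_p$ be the field whose time-$t$ map is the dilation about $p$ with ratio $e^{-t}$. A \emph{local dilation at $p$} is a time-$t$ map, $t\ge0$, of a compactly supported admissible field that equals $E_p$ near $p$. For $\rho<\rho'$, any contracting dilation about $p$ agrees on $B(p,\rho)$ with a local dilation in $\D(B(p,\rho'))$.

\bigskip
\noindent\textbf{Patching and perfectness.} Maps with well separated supports can be combined without losing control.

\begin{lemma}\label{patch lem}
Let $B_i\subset N$ be finitely or countably many balls such that the balls $7B_i$ are disjoint. Let $f_i$ be $\eta$-quasisymmetric and supported in $B_i$. Then the map $F$ equal to $f_i$ on $B_i$, and to the identity elsewhere, is quasisymmetric with control function $25\eta(t)+5t$.
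\end{lemma}

\begin{proof}
Suppose $x$ and $y$ do not lie in a common ball $7B_i$. If $x\in B_i$ and $B_i$ has radius $r$, then $x$ moves by at most $2r$, while $d(x,y)\ge6r$. The same holds for $y$. So $F$, and likewise each $f_i$, multiplies $d(x,y)$ by a factor in $[1/3,5/3]$.

If $x$ lies in no $7B_i$, it follows that ratios of distances from $x$ change by a factor of at most $5$. If $x\in7B_i$, then $d(Fx,Fy)$ and $d(f_ix,f_iy)$ agree up to a factor of $5$ for every $y$. This gives the stated bound.
\end{proof}

The next lemma is Anderson's construction \cite{Anderson}, carried out with similarities.

\begin{lemma}\label{perfect lem}
For each $\eta$ there is $\eta'$ such that every $\eta$-quasisymmetric map $f$ supported in a ball $B\subset N$ is a commutator $[a,b]$ of $\eta'$-quasisymmetric maps supported in $30B$. One can take $b\in\D(30B)$.
\end{lemma}

\begin{proof}
We may assume $B=B(0,1)$. Choose $p$ with $\|p\|=10$, and let $s$ be the dilation about $p$ with ratio $1/10$. For $j\geq 0$, the points of $7s^j(B)$ have distance between $3\cdot10^{-j}$ and $17\cdot10^{-j}$ from $p$, so these balls are disjoint. Patch the maps $s^jfs^{-j}$, $j\ge0$, to obtain $a$. Fix $b\in\D(B(p,13))$ equal to $s$ on $B(p,12)$. Then $bab^{-1}$ is the patching of the same maps for $j\ge1$, so $[a,b]=f$.
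\end{proof}

\noindent\textbf{Fragmentation.} We need the usual fragmentation of smooth isotopies with a polynomial bound on the number of pieces.

\begin{lemma}\label{frag lem}
Let $U$ be open in $M$ or $N$, and $e\in\D(U)$. There are $A,\Lambda$ such that for all sufficiently small $r$ one can find $\Lambda$-bi-Lipschitz maps
\[ \id=e_0,\ e_1,\ \dots,\ e_J=e \]
in $\D(U)$, with $J\le r^{-A}$, such that each $e_je_{j-1}^{-1}$ lies in $\D(B)$ for a ball $B\subset U$ of radius $r$.
\end{lemma}

\begin{proof}
Let $(e^t)$ be an isotopy to $e$ generated by fields $V_t$ supported in a compact set $K\subset U$. Fix an auxiliary Riemannian metric. For small $r$, a set of Riemannian diameter at most $r^3$ near $K$ has diameter less than $r/4$ in our metric.

Choose a partition of unity $\chi_1,\dots,\chi_L$ on a neighborhood of $K$, whose supports meet $K$ and have Riemannian diameter at most $r^3$. We can arrange that $L$, and the $C^2$ norms of the sums $\xi_l=\chi_1+\dots+\chi_l$, are bounded by a fixed power of $1/r$. So are the $C^1$ norms of the fields $\xi_l\cdot V_t$.

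Divide $[0,1]$ into equal intervals $[t_i,t_{i+1}]$ whose length is comparable to a high fixed power of $r$. Let $u_{i,l}$ be the flow of $\xi_l\cdot V_t$ over the $i$th interval. It is $C^1$-close to the identity, and its trajectories have diameter less than $r/4$. List the maps $u_{i,l}\,e^{t_i}$ in lexicographic order, noting that $u_{i,0}=\id$ and $u_{i,L}\,e^{t_i}=e^{t_{i+1}}$. They are uniformly bi-Lipschitz. The fields defining $u_{i,l}$ and $u_{i,l-1}$ agree off the support of $\chi_l$. Hence $u_{i,l}u_{i,l-1}^{-1}\in\D(B)$, where $B$ is a ball of radius $r$ about a point of $K$ in that support.
\end{proof}

Since the balls in this proof are centered in a fixed compact set, $\D(U)$ is generated by the groups $\D(U_i)$ for any open cover $\{U_i\}$ of $U$.

\bigskip
\noindent\textbf{Stretching.} The last construction has no bi-Lipschitz counterpart. It is a smooth truncation of the radial map $x\mapsto\|x\|^\alpha x$, and it is the source of the rigidity.

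\begin{lemma}\label{stretch lem}
For each $\alpha\ge1$ there is $\eta_\alpha$ with the following property. For every $p\in N$ and integer $j\ge0$, there is an $\eta_\alpha$-quasisymmetric map $h$, a product of local dilations at $p$ supported in $B(p,1)$, which agrees on $B(p,4^{-j})$ with the dilation about $p$ of ratio $4^{-\alpha j}$.
\end{lemma}

\begin{proof}
Take $p=0$ and $\lambda=4^{-\alpha}$. Fix a local dilation $k\in\D(B(0,1))$ equal to $\delta_\lambda$ on $B(0,1/2)$. Put
\[ s_i=(\lambda/4)^i,\qquad k_i=\delta_{s_i}k\,\delta_{s_i}^{-1},\qquad h=k_{j-1}\cdots k_0 . \]
By induction, $k_{i-1}\cdots k_0$ equals $\delta_{\lambda^i}$ on the closed ball of radius $4^{-i}$. It takes this ball onto the closed ball of radius $s_i$, which contains the supports of all later factors. It remains to bound the distortion. Implied constants will depend only on $\alpha$.

Define the \emph{level} of $x$ to be the largest $i\in\{1,\dots,j\}$ with $\|x\|\le4^{-i}$, or $0$ if there is none. Suppose $x$ has level $i$ and $\|y\|\le\|x\|$. We claim that
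\begin{equation}\label{stretch eq}
d(hx,hy)\asymp\lambda^i\,d(x,y).
\end{equation}
If $y$ has level at most $i+1$, then $h$ agrees at both points with $k_{i+1}k_i\delta_{\lambda^i}$, where factors of index at least $j$ are omitted. The $k_i$ are uniformly bi-Lipschitz, so \eqref{stretch eq} holds. Otherwise $\|y\|\le\|x\|/4$ and $\|hy\|\le s_{i+2}\le\|hx\|/4$. Since $\|hx\|=\|k_i\delta_{\lambda^i}x\|\asymp\lambda^i\|x\|$, we again obtain \eqref{stretch eq}.

Let $\mu(x,y)$ be the number $\max(\|x\|,\|y\|)$, truncated to lie in $[4^{-j},1]$. Then \eqref{stretch eq} says that $d(hx,hy)\asymp\mu(x,y)^\alpha d(x,y)$. If $d(x,y)=t\,d(x,z)$, the triangle inequality gives $\mu(x,y)\le(1+2t)\mu(x,z)$. So we may take $\eta_\alpha(t)=Ct(1+2t)^\alpha$.
\end{proof}

\section{Proof of Theorem \ref{cover thm}}\label{main sec}

Fix $G$, $X$ and $\phi$ as in the theorem, and scale the metric $d_X$ so that $X$ has diameter $1$. We abbreviate $\phi(g)(x)$ to $gx$, and put
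\[ |g|=\sup_{x\in X}d_X(x,gx). \]
Thus $|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$.

There are four steps. We first show that $\phi$ preserves uniform control of distortion. A counting argument then shows that maps with small support act with polynomially small displacement. In the third step we combine this with the stretching maps to construct $\pi$, and in the fourth we show that it is an equivariant covering. The local quasisymmetry of $\pi$ is proved in Section \ref{qs sec}.

\subsection*{Step 1: automatic boundedness}

Let $W_k$ be the set of $g\in G$ such that both $\phi(g)$ and its inverse are quasisymmetric with control function $k\max(t^k,t^{1/k})$. These sets increase with $k$. Every quasisymmetric embedding of a uniformly perfect space has a control function of this form \cite[Theorem 11.3]{Heinonen}, so their union is $G$.

Call a subset of $G$ \emph{bounded} if it lies in some $W_k$. Finite sets are bounded, as are inverses and products of bounded sets. Comparing $d_X(x,y)$ with the distance from $x$ to a point at least $1/2$ away gives
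\begin{equation}\label{holder eq}
d_X(gx,gy)\le k2^k\,d_X(x,y)^{1/k}\qquad(g\in W_k).
\end{equation}
In particular,
\begin{equation}\label{conj eq}
|gwg^{-1}|\le k2^k\,|w|^{1/k}\qquad(g\in W_k,\ w\in G).
\end{equation}

\begin{proposition}\label{bounded prop}
For every chart and every $\eta$, the set $\Q(\eta)$ is bounded.
\end{proposition}

The proof is the diagonal and commutator argument that Rosendal \cite{Rosendal} and Mann \cite{Mann} use to prove automatic continuity for homeomorphism groups. We apply it to an exhaustion of the group, as Bergman \cite{Bergman} did for symmetric groups.

\begin{proof}
Let $\eta'$ be given by Lemma \ref{perfect lem}.

\begin{claim}\label{diag claim}
For each ball $B\subset B(0,1)$ there are a ball $B'$ with $7B'\subset B$ and an integer $k$, such that every $\eta'$-quasisymmetric map supported in $B'$ agrees on $7B'$ with an element of $W_k$ supported in $B$.
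\end{claim}

Choose balls $B_1,B_2,\dots$ with the $7B_i$ disjoint and contained in $\frac12B$. If the claim is false, then for each $i$ it fails for $B'=B_i$ and $k=i$, as witnessed by some map $f_i$. By Lemma \ref{patch lem} these maps patch to an element of $G$ supported in $B$. This element lies in some $W_i$ and agrees with $f_i$ on $7B_i$, a contradiction.

Apply the claim to $B(0,1)$ to obtain $B'$, and then to $B'$ to obtain $B''$. Let $a,b$ be $\eta'$-quasisymmetric and supported in $B''$. There are elements $w_a,w_b$ of a fixed $W_k$ such that $w_b=b$ on $7B'$, while $w_a$ is supported in $B'$ and equals $a$ on $7B''$. Then $b^{-1}w_b$ commutes with $w_a$ and $b$, and $a^{-1}w_a$ commutes with $a$ and $b$. Therefore
\[ [w_a,w_b]=[w_a,b]=[a,b]. \]
By Lemma \ref{perfect lem}, the $\eta$-quasisymmetric maps supported in $\frac1{30}B''$ form a bounded set. Finally, some element of $\D(M)$ restricts to a similarity of $B(0,10)$ onto $\frac1{30}B''$, and it conjugates $\Q(\eta)$ into this set.
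\end{proof}

\subsection*{Step 2: small support gives small displacement}

This is the step that uses the doubling hypothesis.

\begin{proposition}\label{small prop}
For every chart and every $\eta$ there are $C,c>0$ such that $|f|\le Cr^c$ whenever $f\in\Q(\eta)$ is supported in a ball $B(p,r)$ with $p\in B(0,2)$ and $r\le1$.
\end{proposition}

\begin{proof}
Since $|f|\le1$, we may assume $r$ is small. Write $f=[a,b]$ as in Lemma \ref{perfect lem}. Along a geodesic in $B(0,2)$, choose $m\ge1/(420r)$ points $p_i$ such that the balls $B(p_i,210r)$ are disjoint. Let $\tau_i$ be the truncated translation by $p_ip^{-1}$, and put
\[ a_i=\tau_ia\tau_i^{-1},\qquad b_i=\tau_ib\tau_i^{-1},\qquad a_I=\prod_{i\in I}a_i\quad(I\subset\{1,\dots,m\}). \]
By Lemma \ref{patch lem} and Proposition \ref{bounded prop}, all the $\tau_i$, $b_i$ and $a_I$ lie in one set $W_k$, with $k$ independent of $f$, $p$ and $r$.

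As $X$ is doubling, there is $D>0$ such that $X$ has an $\epsilon$-dense subset of size at most $\epsilon^{-D}$ for all small $\epsilon$. Put $\epsilon=m^{-1/(3kD)}$. Choose such an $\epsilon$-dense set $P$, and such an $\epsilon^{2k}$-dense set $P'$. To each $g\in W_k$ assign a function $P'\to P$ that approximates $g$ to within $\epsilon$. By \eqref{holder eq}, two elements with the same function differ by at most $4\epsilon$ at every point of $X$, once $\epsilon$ is small. The number of functions is at most
\[ (\epsilon^{-D})^{\epsilon^{-2kD}}<2^{\epsilon^{-3kD}}=2^m . \]
So there are $I\ne I'$ such that $w=a_Ia_{I'}^{-1}$ satisfies $|w|\le4\epsilon$.

Exchanging $I$ and $I'$ if necessary, pick $i\in I\setminus I'$. Then $a_i^{-1}w$ commutes with $a_i$ and $b_i$, so
\[ \tau_if\tau_i^{-1}=[a_i,b_i]=[w,b_i]=w\cdot b_iw^{-1}b_i^{-1}. \]
Two applications of \eqref{conj eq} give $|f|\le C\epsilon^{1/k^2}$. Since $\epsilon$ is at most a constant times a fixed positive power of $r$, this proves the proposition.
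\end{proof}

We also need a bound in the opposite direction.

\begin{lemma}\label{lower lem}
Fix a chart, and suppose some element of $\D(B(0,1))$ moves $x\in X$. There are $\eta$, $A$, $r_0$ and a neighborhood $O$ of $x$ with the following property. For all $y\in O$ and $r<r_0$, there are $p\in B(0,1)$ and $f\in\Q(\eta)\cap\D(B(p,r))$ with $d_X(y,fy)\ge r^A$.
\end{lemma}

\begin{proof}
Let $e$ be such an element, and choose $O$ on which $d_X(y,ey)$ is bounded below. Apply Lemma \ref{frag lem} with radius $r/\Lambda$. The number of steps is polynomial in $1/r$, so for small $r$ some $d_X(e_{j-1}y,e_jy)$ is at least a fixed power of $r$. The $e_j$ lie in a bounded set independent of $r$. By \eqref{holder eq}, the element $f=e_{j-1}^{-1}e_j$ therefore also moves $y$ by at least a fixed power of $r$. It is $\Lambda^2$-bi-Lipschitz. It is the conjugate of $e_je_{j-1}^{-1}$ by a $\Lambda$-bi-Lipschitz map, so it lies in $\D(B(p,r))$ for some $p\in B(0,1)$.
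\end{proof}

\subsection*{Step 3: each point of $Y$ lies over one point of $M$}

Conjugating by a stretching map makes the displacement of $f$ smaller than any prescribed power of $r$. Since the stretching map acts quasisymmetrically on $X$, it must then contract $X$ in every direction, including directions unrelated to $f$. The next lemma makes this precise.

\begin{lemma}\label{squeeze lem}
Fix a chart, $\eta$ and $\beta>0$. There are a bounded set $\mathcal H\subset G$ and a constant $C$ with the following property. If $f\in\Q(\eta)$ is supported in $B(p,r)$, with $p\in B(0,2)$ and $r\le1$, then there is $h\in\mathcal H$, a product of local dilations at $p$, such that
\[ d_X(y,z)\le d_X(y,fy)\quad\Longrightarrow\quad d_X(hy,hz)\le Cr^\beta\qquad(y,z\in X). \]
\end{lemma}

\begin{proof}
Let $c$ be the exponent of Proposition \ref{small prop} for $\eta$. Choose $\alpha\ge\max(1,\beta/c)$, and put $\mathcal H=\Q(\eta_\alpha)$. This lies in some $W_k$.

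Take $h$ from Lemma \ref{stretch lem}, with $4^{-j-1}<r\le4^{-j}$. It is a similarity on the support of $f$. Thus $hfh^{-1}$ is $\eta$-quasisymmetric, for the \emph{same} $\eta$, and is supported in a ball about $p$ of radius at most $\min(1,(4r)^\alpha)$. Hence
\[ d_X(hy,hfy)\le|hfh^{-1}|\le C'r^\beta . \]
If $d_X(y,z)\le d_X(y,fy)$, then $d_X(hy,hz)\le k\,d_X(hy,hfy)$ because $h\in W_k$.
\end{proof}

As in the reconstruction arguments of \cite{Rubin} and \cite{CM}, we locate a point of $X$ by the subgroups that move it. For $x\in X$, let $\Sigma(x)$ be the set of $p\in M$ such that, for every open $U\ni p$, some element of $\D(U)$ moves $x$. By fragmentation, $\D(U)$ fixes $x$ whenever $U$ is disjoint from $\Sigma(x)$. In particular, $\Sigma(x)$ is nonempty exactly when $x\in Y$.

\begin{proposition}\label{single prop}
For $x\in Y$, the set $\Sigma(x)$ is a single point.
\end{proposition}

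\begin{proof}
Otherwise there are two disjoint charts centered at points of $\Sigma(x)$. For small $r$, Lemma \ref{lower lem} in the first chart provides a map $f\in\Q(\eta)$, supported in a ball of radius $r$, with $d_X(x,fx)\ge r^A$. In the second chart, fix $e\in\D(B(0,1))$ with $ex\ne x$.

Apply Lemma \ref{frag lem} to $e$ with a small radius $s$, and put $x_j=e_jx$. By Proposition \ref{small prop},
\[ d_X(x_j,x_{j+1})\le Cs^c . \]
On the other hand, $f$ commutes with the $e_j$, which lie in a bounded set independent of $s$. So \eqref{holder eq} gives an exponent $A'$, independent of $r$ and $s$, such that for small $r$
\[ d_X(x_j,fx_j)=d_X(e_jx,e_jfx)\ge r^{A'} . \]
Take $s=r^{2A'/c}$. For small $r$ we then have $d_X(x_j,x_{j+1})\le d_X(x_j,fx_j)$ for all $j$. The number of steps is at most $r^{-A''}$, where $A''$ is independent of $r$.

Now apply Lemma \ref{squeeze lem} with $\beta=A''+1$, and sum along the chain. We obtain $h$, in a bounded set independent of $r$, with
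\[ d_X(hx,hex)\le Cr . \]
Applying \eqref{holder eq} to $h^{-1}$ and letting $r\to0$ gives $ex=x$, a contradiction.
\end{proof}

Define $\pi:Y\to M$ by $\Sigma(x)=\{\pi(x)\}$. This map is $\D(M)$-equivariant, and
\begin{equation}\label{local eq}
\text{$\pi^{-1}(U)$ is the set of points not fixed by $\D(U)$}
\end{equation}
for every open $U\subset M$. That set is open, so $\pi$ is continuous.

\subsection*{Step 4: $\pi$ is an equivariant covering}

\begin{lemma}\label{dilation lem}
In any chart, a local dilation at $p\in B(0,2)$ fixes every point of $\pi^{-1}(p)$.
\end{lemma}

\begin{proof}
Let $k^t$ be the flow of a field equal to $E_p$ near $p$, and fix $T\ge0$. Conjugating one cutoff of $E_p$ by dilations about $p$, we obtain flows $k_s^t$ of the same kind, supported in $B(p,s)$. The maps $k_s^T$ are uniformly bi-Lipschitz as $s\to0$.

The isotopy $(k_s^t)^{-1}k^t$, $0\le t\le T$, is the identity on a fixed neighborhood of $p$. So its endpoint lies in $\D(M\setminus\{p\})$. If $\pi(x)=p$, it follows that $k^Tx=k_s^Tx$. By Proposition \ref{small prop}, the right side tends to $x$ as $s\to0$.
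\end{proof}

\begin{lemma}\label{injective lem}
The map $\pi$ is locally injective.
\end{lemma}

\begin{proof}
Let $x\in Y$, and take a chart centered at $\pi(x)$. Let $\eta,A,r_0,O$ be as in Lemma \ref{lower lem}. Suppose $y,z\in O$ are distinct, $\pi(y)=\pi(z)=p$, and $d_X(y,z)=r^A$ with $r<\min(r_0,1/2)$.

There is $f\in\Q(\eta)\cap\D(B(p',r))$, with $p'\in B(0,1)$, such that $d_X(y,fy)\ge d_X(y,z)$. Since $f$ moves $y$, \eqref{local eq} shows that $p\in B(p',r)$. So $f$ is supported in $B(p,2r)$. Apply Lemma \ref{squeeze lem} at $p$, with $\beta=A+1$. The resulting map $h$ fixes $y$ and $z$ by Lemma \ref{dilation lem}. Therefore
\[ r^A=d_X(hy,hz)\le Cr^{A+1}, \]
and $r\ge1/C$. Thus $\pi$ is injective on every sufficiently small neighborhood of $x$.
\end{proof}

\begin{proposition}\label{sheet prop}
Let $U=B(0,1)$ in a chart. Each $\D(U)$-orbit in $\pi^{-1}(U)$ is open, and $\pi$ maps it homeomorphically onto $U$. In particular, $\pi$ is a covering map.
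\end{proposition}

\begin{proof}
Let $\pi(y)=p\in U$, and suppose $g\in\D(U)$ fixes $p$. Let $\gamma_t$ be a local dilation at $p$ that has ratio $t$ on $B(p,2)$. The maps $g_t=\gamma_tg\gamma_t^{-1}$ are uniformly bi-Lipschitz and supported in $B(p,2t)$, so $g_ty\to y$ as $t\to0$. They fix $p$, so $g_ty=y$ for small $t$ by Lemma \ref{injective lem}. Since $\gamma_t$ fixes $y$, so does $g$.

As $\D(U)$ is transitive on $U$, the orbit of $y$ is therefore the image of a $\D(U)$-equivariant section $\sigma:U\to Y$. If $q'$ is at small distance $s$ from $q\in U$, a rescaled truncated translation takes $q$ to $q'$ and is supported in $B(q,10s)$. These maps are uniformly bi-Lipschitz, so $\sigma$ is continuous by Proposition \ref{small prop}.

Finally, if $z$ is close to $\sigma(q)$, then so is $\sigma(\pi(z))$. Local injectivity gives $z=\sigma(\pi(z))$. So the image of $\sigma$ is open.
\end{proof}

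So far we have only described the action of smooth maps. The last lemma extends this to all of $G$.

\begin{lemma}\label{rough lem}
Let $U=B(0,1)$ in a chart, and let $g\in G$ be supported in $U$. Then $g$ fixes every point $x\in X\setminus\pi^{-1}(U)$.
\end{lemma}

\begin{proof}
Choose $\rho<1$ such that $B(0,\rho)$ contains the support of $g$, and also contains $\pi(gx)$ if $gx\in\pi^{-1}(U)$. Let $\gamma_t\in\D(U)$ agree with $\delta_t$ on $B(0,\rho)$. It fixes $x$. The maps $\gamma_tg\gamma_t^{-1}$ are uniformly quasisymmetric and supported in $B(0,t)$, so
\[ \gamma_t(gx)=\gamma_tg\gamma_t^{-1}x\longrightarrow x\qquad(t\to0). \]
If $gx$ lay in a sheet $\sigma(U)$, the left side would converge to $\sigma(0)\in\pi^{-1}(U)$, which is impossible. So $gx\notin\pi^{-1}(U)$. Then $\gamma_t$ fixes $gx$, and $gx=x$.
\end{proof}

Now let $f\in G$ and $x\in Y$, and let $U$ be the unit ball of a chart centered at $f(\pi(x))$. Some $e\in\D(f^{-1}U)$ moves $x$. Then $fef^{-1}$ is supported in $U$ and moves $fx$, so $fx\in\pi^{-1}(U)$ by Lemma \ref{rough lem}. As $U$ can be arbitrarily small, $fx\in Y$ and $\pi(fx)=f(\pi(x))$. This proves Theorem \ref{cover thm}, apart from its last sentence.

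\section{Geometry and scope of the theorem}

\subsection{The covering is locally quasisymmetric}\label{qs sec}

We keep the notation of Section \ref{main sec}.

\begin{proposition}\label{qs prop}
Suppose that $\dim M\ge2$, or that $M$ is the round circle, $G=\QS(M)$ and $\pi$ is a homeomorphism. Then the sections $\sigma$ of Proposition \ref{sheet prop} are quasisymmetric on $B(0,1/10)$. (For the circle we use charts proportional to arc length.)
\end{proposition}

\begin{proof}
Put $d'(a,b)=d_X(\sigma a,\sigma b)$. We first find $C$ such that, for $z\in B(0,1/10)$ and $t\le1/5$,
\begin{equation}\label{round eq}
d(z,a),\ d(z,b)\in[t/2,2t]\quad\Longrightarrow\quad d'(z,a)\le Cd'(z,b).
\end{equation}
Suppose that an element of $W_k$ fixes $\sigma z$ and exchanges $\sigma a$ with $\sigma b$. Then the ratio $R=d'(z,a)/d'(z,b)$ satisfies $R\le k\max(R^{-k},R^{-1/k})$, so $R\le k$. It suffices to produce enough such exchanges in one bounded set.

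Let $\dim M\ge2$. The group $\D(B(0,3))$ is transitive on ordered triples of distinct points of $B(0,3)$. So each pair $a,b$ with $\|a\|,\|b\|\in[1/2,2]$ and $d(a,b)\ge1/4$ is exchanged by an element fixing $0$. Nearby pairs are handled by conjugating with small truncated translations. By compactness, these exchanges can be chosen uniformly bi-Lipschitz. Conjugating by similarities and using Proposition \ref{bounded prop} proves \eqref{round eq} when $d(a,b)\ge t/4$. If $d(a,b)<t/4$, compare both points with a third point at distance $t/2$ or $2t$ from $z$, and at least $t/2$ from $a$.

For the circle, let $\iota$ be the reflection that reads $x\mapsto-x$ in the chart. The maps $\tau_z\iota\tau_z^{-1}$ form a bounded set, and act as $x\mapsto2z-x$ on $B(z,1)$. If $a$ and $b$ are on opposite sides of $z$, we exchange them by following this reflection with a uniformly bi-Lipschitz piecewise linear map that fixes $z$ and is supported near it. Two points on the same side are compared with a point on the other side. This proves \eqref{round eq}.

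Now let $x,y,z\in B(0,1/10)$ with $d(x,y)\le d(x,z)=t$. If $d(x,y)\ge t/2$, then $d'(x,y)\le Cd'(x,z)$. Otherwise $d(z,y)\in[t/2,2t]$, and \eqref{round eq} at $z$ gives
\[ d'(x,y)\le d'(x,z)+d'(z,y)\le(1+C)\,d'(x,z). \]
This says that $\sigma$ is weakly quasisymmetric. A weakly quasisymmetric embedding of a path connected doubling space in a doubling space is quasisymmetric \cite[Theorem 10.19]{Heinonen}.
\end{proof}

This completes the proof of Theorem \ref{cover thm}. For spheres, the covering is trivial.

\begin{lemma}\label{component lem}
If $M$ is a standard sphere, each component of $Y$ is open in $X$ and is mapped homeomorphically onto $M$ by $\pi$.
\end{lemma}

\begin{proof}
The components are open because $Y$ is an open subset of $X$ and a manifold. If $M$ is simply connected we are done.

Let $M=\R/\Z$. Each component $Y_0$ is $\D(M)$-invariant, by fragmentation and Proposition \ref{sheet prop}. As a covering space it is $\R/m\Z$ for some integer $m\geq0$. If $m\ne1$, choose a prime $q$ dividing $m$. The rotation by $1/q$ acts on $Y_0$ as translation by $1/q+j$ for some integer $j$. Its $q$th power is trivial, but acts as translation by $1+qj\notin m\Z$. So $m=1$.
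\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere thm}]
Since $\phi$ is injective, Theorem \ref{cover thm} applies. By Lemma \ref{component lem}, a component of $Y$ is compact and open, so it is all of $X$. Hence $\psi=\pi^{-1}$ is an equivariant homeomorphism $S\to X$. It is locally quasisymmetric by Proposition \ref{qs prop}, and a locally quasisymmetric embedding of a compact space is quasisymmetric \cite[Theorem 2.23]{TV}.
\end{proof}

\subsection{The hypotheses}

\noindent\textbf{Doubling is necessary.} Scale $M$ to have diameter at most $1$, and put $\rho=1/(2+\log(1/d))$. This is a metric, being an increasing concave function of $d$. Elements of $\QS(M)$ are bi-H\"older for $d$, so they are bi-Lipschitz for $\rho$. Thus $\QS(M)$ acts faithfully by bi-Lipschitz maps on the compact connected space $(M,\rho)\times[0,1]$.

\medskip
\noindent\textbf{Fixed points and infinite covers occur.} Let $M$ be a closed hyperbolic surface, and $G$ the group of its quasiconformal homeomorphisms homotopic to the identity. Lifting to the universal cover gives a quasisymmetric action of $G$ on the closed disc, trivial on the boundary. Here $Y$ is the open disc.

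\medskip
\noindent\textbf{Kernels.} The proof of Theorem \ref{sphere thm} uses injectivity only to know that $\phi$ is nontrivial on $\D(S)$. By Lemma \ref{perfect lem}, a homomorphism that is trivial on $\D(S)$ is trivial on every map supported in a chart. So the homomorphisms not covered by our argument all factor through the quotient of $\QS(S)$ by the normal subgroup that these maps generate. We make no claim about that quotient.

\section{Applications}\label{applications sec}

\subsection{Extension problems and dimension}

\begin{proof}[Proof of Corollary \ref{dream cor}]
A quasiconformal homeomorphism of $B^{n+1}$ extends by reflection to a quasiconformal homeomorphism of $S^{n+1}$, so it is quasisymmetric on the closed ball. The orientation preserving subgroup of $\QS(S^n)$ is locally full. If it embedded as in the statement, Theorem \ref{cover thm} would give a nonempty open subset of the closed $(n+1)$-ball that is locally homeomorphic to $\R^n$. This contradicts invariance of domain.
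\end{proof}

An extension homomorphism is injective, so the case $n=1$ contains the theorem of Epstein and Markovic quoted in the introduction.

\begin{proof}[Proof of Corollary \ref{dim cor}]
Apply Theorem \ref{cover thm} with $X=M'$, and use invariance of domain.
\end{proof}

\subsection{Quasi-isometry groups}

We use the following standard facts about the spaces in Corollary \ref{qi cor}. Their boundaries, with visual metrics, are compact, doubling and uniformly perfect \cite{BS,Coornaert}. Passing to boundary values gives a bijection from quasi-isometries between two such spaces, up to bounded distance, to quasisymmetric homeomorphisms between their boundaries \cite{Paulin,BS}. The boundary of a real or complex hyperbolic space is quasisymmetric to a standard sphere \cite{Pansu}.

\begin{proof}[Proof of Corollary \ref{qi cor}]
We are given an injective homomorphism $\QS(S)\to\QS(X)$, where $S=\partial Z$ and $X=\partial Z'$. By Theorem \ref{cover thm} and Lemma \ref{component lem}, $X$ has a nonempty open connected subset. The isometry group of $Z'$ acts minimally on $X$, so finitely many translates of this subset cover $X$. Thus $X$ has finitely many components.

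A nonelementary hyperbolic group has one end or infinitely many, and the boundary of a rank one symmetric space is a sphere. So $X$ is connected. Theorem \ref{sphere thm} now gives a quasisymmetric conjugacy $\partial Z\to\partial Z'$, which is the boundary map of the required quasi-isometry.
\end{proof}

For the remaining rank one symmetric spaces, the quaternionic hyperbolic spaces and the octonionic plane, Pansu \cite{Pansu} showed that every quasi-isometry is at bounded distance from an isometry. Corollary \ref{qi cor} therefore covers, as source, every rank one symmetric space whose quasi-isometry group is larger than its isometry group.

\end{document}
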